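# Kazhdan lattices fix a point in every polyhedral CAT(0) space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a lattice in a semisimple Lie group with property (T). We prove that every isometric action of $\Gamma$ on a piecewise Euclidean or piecewise hyperbolic CAT(0) complex, of any dimension, has a fixed point. In particular, closed quaternionic and Cayley hyperbolic manifolds admit no nonpositively curved polyhedral metric, as predicted by Davis, Okun and Zheng. The main tool is a Bochner formula for maps into polyhedral CAT(0) spaces that requires no bound on the singular set.

## 1. Introduction

### The problem and earlier results

Can a lattice in a real Lie group with property (T) act on a CAT(0) polyhedral complex without a fixed point? Here cells have constant curvature. The known results restrict the complex, its dimension, or the lattice.

* **Special complexes.** Fixed point theorems are known for Euclidean buildings (Margulis; Gromov–Schoen [GS]; Breiner–Dees–Mese [BDM]) and cube complexes (Niblo–Reeves [NR]). Daskalopoulos and Mese extended harmonic map rigidity to complexes in which any two adjacent cells lie in a totally geodesic smooth manifold, such as hyperbolic buildings; see [DM]. The harmonic map proofs need a singular set of codimension two. For general complexes it can be a hypersurface [GS, Introduction].
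* **Low dimension.** Farb [Fa] introduced property $\mathrm{FA}_d$, the fixed point property for $d$-dimensional CAT(0) complexes. Frączyk and Lowe [FL] proved $\mathrm{FA}_2$ for cocompact lattices in $F_4^{-20}$, and $\mathrm{FA}_{\lfloor m/8\rfloor-1}$ for those in $\mathrm{SL}_m(\mathbb R)$. Bader, Bader, Bader and Sauer [BBBS] then proved Farb's conjecture: irreducible Kazhdan lattices of rank $r$ have $\mathrm{FA}_{r-1}$. In these dimensions, both papers also treat contractible complexes with no curvature condition, which we do not.
* **Special lattices.** Arguments with unipotents handle $\mathrm{SL}_m(\mathbb Z)$, $m\ge3$, in all dimensions; see [Fa, §1]. Cocompact irreducible lattices in products satisfy CAT(0) superrigidity [Mo, GKM].

A related question asks which nonpositively curved closed manifolds admit a nonpositively curved piecewise Euclidean metric [DOZ, Question A]. Real hyperbolic manifolds do [CDM]. Irreducible locally symmetric manifolds of higher rank do not [DOZ, Le]. Davis, Okun and Zheng speculated that the answer is also negative in the remaining rank one cases. Panov [Pa] then found such a metric on a compact quotient of the complex 2-ball. To my knowledge, the quaternionic and Cayley cases have remained open.

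### Results

A *cell* in a CAT(0) space is a subset isometric to an open convex subset of the simply connected $k$-dimensional space of constant curvature $\kappa$. Both $k\geq0$ and $\kappa\le0$ may depend on the cell. We call a complete CAT(0) space *polyhedral* if every separable subset is covered by countably many cells.

Every CAT(0) piecewise Euclidean or piecewise hyperbolic complex with finitely many shapes is polyhedral, whether or not it is locally finite. Indeed, it is complete [BH, I.7], and its open cells are isometrically embedded because local geodesics are geodesics. Each open $k$-cell is open in the $k$-skeleton, so a separable set meets only countably many of them.

**Theorem A.** *Let $G$ be a connected semisimple Lie group with finite centre and property (T), that is, with no factor locally isomorphic to $\mathrm{SO}(m,1)$ or $\mathrm{SU}(m,1)$. Let $\Gamma<G$ be a lattice. Then every isometric action of $\Gamma$ on a polyhedral CAT(0) space has a fixed point.*

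The action need not be cellular or semisimple. In particular, $\Gamma$ has $\mathrm{FA}_d$ for every $d$, for complexes as above.

**Corollary B.** *Let $M$ be a closed quaternionic hyperbolic manifold of real dimension at least $8$, or a closed Cayley hyperbolic manifold. Then $M$ is not homotopy equivalent to any locally CAT(0) piecewise Euclidean or piecewise hyperbolic complex with finitely many shapes. Its fundamental group is a CAT($-1$) group with no unbounded action on a polyhedral CAT(0) space.*

**Theorem C.** *A closed Kähler manifold of complex dimension at least $2$ is not homotopy equivalent to any finite, locally CAT($-1$), piecewise hyperbolic complex.*

Applied to a manifold cover of Panov's example, Theorem C gives a hyperbolic group that has a finite piecewise Euclidean locally CAT(0) classifying space but no finite piecewise hyperbolic locally CAT($-1$) one, in any dimension.

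### Method

We adapt the idea of He, Liu and Mok [HLM]. A harmonic map to a building gives multivalued 1-forms. They encode these in a globally defined pseudo-metric on the locally symmetric space. Its curvature has a sign as a current and vanishes at generic points, so a metric rigidity theorem forces the pseudo-metric to be zero.

Our pseudo-metric is the pull-back tensor $\pi$ of an almost harmonic map. We show that its linearized curvature is a measure whose singular part has a sign (§§3–4). The absolutely continuous part is that of a smooth map into a single cell (§5). An integral formula in the tradition of Matsushima [Ma] and Mok–Siu–Yeung [MSY] then plays the role of metric rigidity (§§6–8).

The singular curvature turns out to be a nonpositive combination of squares of decomposable 2-forms. This is Petrunin's cosectional condition, which arose in the study of polyhedral approximation [Pe].

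## 2. Preliminaries

All CAT(0) spaces are complete. Write $[y_0,y_1]_\theta$ for the point at fraction $\theta$ along the geodesic from $y_0$ to $y_1$. We use the following facts [BH, St]:

$$d^2(y,[y_0,y_1]_\theta)\le(1-\theta)d^2(y,y_0)+\theta d^2(y,y_1)-\theta(1-\theta)d^2(y_0,y_1),\tag{2.1}$$

and, for four points with mutual distances $d_{ij}$,

$$d_{13}^2+d_{24}^2\le d_{12}^2+d_{23}^2+d_{34}^2+d_{41}^2-(d_{12}-d_{34})^2.\tag{2.2}$$

The distance is jointly convex. Nearest point projection to a closed convex set is 1-Lipschitz. The barycentre is 1-Lipschitz for the $L^1$ Wasserstein distance. Spaces of $L^2$ maps into a CAT(0) space are CAT(0). Maps are always assumed to have separable range.

**Lemma 2.1.** *If $p$ is the projection to a closed convex set $\sigma$, then $d^2(y,py')\le d^2(y,y')+d^2(y,\sigma)$.*

*Proof.* Put $\rho=d(y,\sigma)$, $\rho'=d(y',\sigma)$ and $y_s=[py',y]_s$. By convexity $d(y_s,\sigma)\le s\rho$, so $d(y',y_s)\geq \rho'-s\rho$. With (2.1), this gives
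$$\rho'^2-2s\rho\rho'\le(1-s)\rho'^2+s\,d^2(y,y')-s(1-s)d^2(y,py').$$
Subtract $\rho'^2$, divide by $s$, let $s\to0$, and use $2\rho\rho'-\rho'^2\le\rho^2$. ∎

We use the Sobolev theory of Korevaar and Schoen [KS, §§1.6–1.9, 2.2–2.3]. A $W^{1,2}$ map $u$ from a Riemannian domain to a CAT(0) space has an integrable, symmetric, positive semidefinite *pull-back tensor* $\pi_u$ with these properties.

* The energy $E(u)=\int\operatorname{tr}\pi_u$ is lower semicontinuous in $L^2$.
* For a smooth vector field $V$, some representative of $u$ is absolutely continuous along almost every flow line, with speed $\pi_u(V,V)^{1/2}$. The difference quotients along the flow converge to this speed in $L^2_{\rm loc}$.

By the second property, composition with a 1-Lipschitz map does not increase $\pi_u$. Likewise, the tensor of a pointwise midpoint or barycentre of maps is at most the average of their tensors.

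**Definition.** Let $0\le a\in L^2$. We say that $u$ has *tension at most $a$* if, on every sufficiently small ball,
$$E(u)\le E(f)+2\int a\,d(u,f)\tag{2.3}$$
for all $W^{1,2}$ maps $f$ that agree with $u$ outside a compact subset of the ball.

**Setting of §§3–5.** Let $u:(\Omega,g)\to Y$ satisfy (2.3) on a coordinate ball $\Omega\subset\mathbb R^n$, $n\ge2$, and write $\pi=\pi_u$. We choose coordinates in which the Riemannian volume is Lebesgue measure, by replacing $x^1$ with $\int\sqrt{\det g}\,dx^1$. Fix a ball $\Omega'\Subset\Omega$. In §§3–4, $Y$ is any CAT(0) space.

For a coordinate segment $[x,x']$, put
$$\mathcal E(x,x')=\int_0^1\pi_{x+s(x'-x)}(x'-x,x'-x)\,ds,\qquad \delta(x,x')=\mathcal E(x,x')-d^2(u(x),u(x')).$$
Statements about segments are meant for each fixed $x'-x$ and almost every $x$. We have $\delta\ge0$. Cauchy–Schwarz on the two parts of the segment and (2.1) give
$$d^2\big(u(x+\theta(x'-x)),\,[u(x),u(x')]_\theta\big)\le\theta(1-\theta)\,\delta(x,x')\le\tfrac14\delta(x,x').\tag{2.4}$$

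## 3. Restrictions to lines are almost geodesic

The next estimate replaces $W^{2,2}$ regularity.

**Proposition 3.1.** *For each $v\in\mathbb R^n$ there is $0\le b_v\in L^1(\Omega')$ such that, for segments in $\Omega'$,*
$$\delta(x,x+tv)\le t^3\int_0^tb_v(x+sv)\,ds.\tag{3.1}$$

*Proof.* Choose $\chi\in C_c^\infty(\Omega)$ equal to $1$ on $\Omega'$, and set
$$V_i=\frac1{n-1}\sum_j\partial_j\big(\chi\,(v_ix_j-v_jx_i)\big).$$
The field $V$ is divergence free, compactly supported, and equal to $v$ on $\Omega'$. After rescaling $v$, we may assume $|V|_g\le1$.

Composition with the flow of $V$ defines isometries $U_s$ of the CAT(0) space $\mathcal L=L^2(\Omega,Y)$, whose metric we call $D$. Define the convex, $U_s$-invariant functional
$$E_V(y)=\sup_{s>0}s^{-2}D^2(y,U_sy).$$
If $y$ is absolutely continuous along almost every flow line, then $E_V(y)$ is the integral of its squared speed. For $W^{1,2}$ maps put
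$$E'(y)=E(y)-E_V(y)=\int\langle g^{-1}-V\otimes V,\pi_y\rangle.$$
The weight in this integral is positive semidefinite.

*Step 1: averaging along $V$.* Let $t=1/k$ with $k\in\mathbb N$. Put $U=U_t$ and $\ell(z)=D(z,Uz)$. For $z\in\mathcal L$, define $m=[z,Uz]_{1/2}$ and $Pz=[U^{-1}m,m]_{1/2}$. By convexity, $\ell(Pz)\le\ell(m)\le\ell(z)$. Three applications of (2.1) give
$$D^2(Pz,y)\le\tfrac12D^2(z,y)+\tfrac14\big(D^2(Uz,y)+D^2(z,Uy)\big)-\tfrac14\ell(z)^2-\tfrac14\ell(m)^2 .$$
By (2.2) for the points $z,y,Uy,Uz$, the sum in parentheses is at most $2D^2(z,y)+\ell(y)^2+\ell(z)^2$. Hence
$$D^2(Pz,y)+\tfrac14\ell(Pz)^2\le D^2(z,y)+\tfrac14\ell(y)^2.\tag{3.2}$$

Now let $z=P^{4k}u$. Let $z'$ be the pointwise barycentre of the maps $U_sz$, with $s$ uniform in $[-t/2,t/2]$. For $0<\epsilon\le t$, couple the measures defining $z'$ and $U_\epsilon z'$ by moving the interval $[-t/2,-t/2+\epsilon]$ by $t$. This gives $D(z',U_\epsilon z')\le\epsilon\,\ell(z)/t$, so $E_V(z')\le\ell(z)^2/t^2$. Also $D(z,z')\le t\,E_V(u)^{1/2}$. Summing (3.2) over the $4k$ steps gives
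$$D^2(z,y)+tE_V(z')\le D^2(u,y)+tE_V(y)\qquad(y\in\mathcal L).\tag{3.3}$$

*Step 2: the other directions cost little.* Constants $C$ are independent of $t$ and $y$. We have $\pi_{z'}\le\int\pi_{U_su}\,d\mu(s)$, where $\mu$ is the law of the sum of $8k$ independent steps $\pm t/2$ and one uniform step in $[-t/2,t/2]$. This law is symmetric, is supported in $[-5,5]$, and has variance at most $3t$.

The function $s\mapsto E'(U_su)$ is smooth, because a change of variables moves the flow onto the smooth weight. Taylor's formula therefore gives $E'(z')\le E'(u)+Ct$. Since $z'=u$ outside the support of $V$, (2.3) yields
$$E_V(u)-E_V(z')\le2\|a\|_2D(u,z')+Ct\le C\big(t+D(u,z)\big).$$
Taking $y=u$ in (3.3), we get $D^2(u,z)\le Ct(t+D(u,z))$. Thus
$$D(u,z)\le Ct,\qquad E_V(u)-E_V(z')\le Ct .$$
For general $y$, (3.3) now gives
$$t\big(E_V(u)-E_V(y)\big)\le Ct^2+D^2(u,y)-D^2(z,y)\le Ct^2+2\int d(u,z)\,d(u,y).$$
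The functions $d(u,z)/t$ are bounded in $L^2$. Let $a_V$ be a weak subsequential limit as $t\to0$. Then
$$E_V(u)\le E_V(y)+2\int a_V\,d(u,y)\qquad\text{for all }y\in\mathcal L.\tag{3.4}$$

*Step 3: straightening segments.* Fix any $t>0$. Let $A$ be a Borel subset of a hyperplane transverse to $v$, with $[x,x+tv]\subset\Omega'$ for $x\in A$. Define $y$ by replacing $u$, on each of these segments, with the geodesic having the same endpoints. Then $y$ is absolutely continuous along almost every flow line.

Apply (3.4) and (2.4). Since $A$ is arbitrary, for almost every $x$ we obtain
$$t^{-1}\delta(x,x+tv)\le\delta(x,x+tv)^{1/2}\int_0^ta_V(x+sv)\,ds .$$
Cauchy–Schwarz gives (3.1) with $b_v=a_V^2$. ∎

Put $m_{t,v}(x)=d\big(u(x),[u(x-tv),u(x+tv)]_{1/2}\big)$. By (2.4) and (3.1),
$$m_{t,v}(x)^2\le2t^3\int_{-t}^tb_v(x+sv)\,ds.\tag{3.5}$$

## 4. The curvature of the pull-back tensor is a measure

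Define the linearized curvature, a distribution on $\Omega'$, by
$$S(\pi)_{ijkl}=\tfrac12\big(\partial_i\partial_l\pi_{jk}+\partial_j\partial_k\pi_{il}-\partial_i\partial_k\pi_{jl}-\partial_j\partial_l\pi_{ik}\big).$$
It has the symmetries of a curvature tensor and satisfies the Bianchi identity
$$\partial_mS_{ijkl}+\partial_iS_{jmkl}+\partial_jS_{mikl}=0.\tag{4.1}$$
The operator $S$ annihilates every tensor of the form $\partial_i\zeta_j+\partial_j\zeta_i$.

We need the theorem of De Philippis and Rindler [DR, Theorem 1.1]. Suppose a vector-valued Radon measure $\mu$ solves a constant coefficient linear system $\mathcal A\mu=0$, and let $|\mu|^s$ be the singular part of its variation. Then, at $|\mu|^s$-almost every point, $d\mu/d|\mu|$ lies in the kernel of the principal symbol of $\mathcal A$ at some real covector $\xi\neq0$.

**Proposition 4.1.** *We have $\pi\in W^{1,1}_{\rm loc}(\Omega')$, and $S=S(\pi)$ is a Radon measure. Write its singular part as $T\,|S|^s$. At $|S|^s$-almost every point there are covectors $\xi,\zeta_1,\zeta_2,\dots$ such that*
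$$T=-\sum_j(\xi\wedge\zeta_j)\otimes(\xi\wedge\zeta_j).\tag{4.2}$$

*Proof.* Fix $v,w$, and consider the parallelogram with vertices $x+t(\pm v\pm w)/2$. Let $\Theta_t(x)$ be the sum of $\mathcal E$ over its two diagonals, minus the sum over its four sides.

First suppose $\pi$ is smooth. The terms of order $t^2$ cancel by the parallelogram law, and odd orders cancel by symmetry. The coefficient of $t^4$ is
$$\tfrac1{12}(\partial_v^2+\partial_w^2)(\pi_{vv}+\pi_{ww})+\tfrac13\partial_v\partial_w\pi_{vw}$$
for the diagonals, and
$$\tfrac1{12}(\partial_v^2\pi_{vv}+\partial_w^2\pi_{ww})+\tfrac14(\partial_w^2\pi_{vv}+\partial_v^2\pi_{ww})$$
for the sides. The difference is $\frac13S(v,w,v,w)$. The map $\pi\mapsto\Theta_t$ is linear and commutes with convolution. So for our integrable $\pi$ we have
$$t^{-4}\Theta_t\longrightarrow\tfrac13S(v,w,v,w)\quad\text{in distributions}.$$

Let $\ell_t^\pm$ be the distances between the images of the endpoints of the two sides parallel to $v$. By (2.2), and since $\delta\ge0$ on the sides,
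$$\Theta_t+(\ell_t^+-\ell_t^-)^2\le\sum_{\text{diagonals}}\delta.\tag{4.3}$$
By (3.1), $t^{-4}$ times the right side is bounded by functions that converge to $b_{v+w}+b_{v-w}$ in $L^1_{\rm loc}$. This has two consequences.

First, $t^{-2}(\ell_t^+-\ell_t^-)$ is bounded in $L^2_{\rm loc}$, as one sees by testing (4.3) against nonnegative functions. Its distributional limit is $\partial_w\sqrt{\pi_{vv}}$. Hence $\sqrt{\pi_{vv}}\in W^{1,2}_{\rm loc}$ for all $v$, and $\pi\in W^{1,1}_{\rm loc}$.

Second,
$$S(v,w,v,w)\le3(b_{v+w}+b_{v-w}).$$
So $S(v,w,v,w)$ is a measure with nonpositive singular part. Finitely many sectional values determine a curvature tensor linearly, so $S$ is a measure. Using rational $v,w$, we see that $T$ is nonpositive on all decomposable bivectors, $|S|^s$-almost everywhere.

Apply [DR] to (4.1). At $|S|^s$-almost every point there is $\xi\ne0$ with $\xi\wedge T(\cdot,\cdot,e_k,e_l)=0$ for all $k,l$. Thus the symmetric operator $T$ on $\Lambda^2\mathbb R^n$ has image in $\xi\wedge\mathbb R^n$. Its eigenvectors with nonzero eigenvalue are therefore decomposable, so those eigenvalues are negative. This is (4.2). ∎

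## 5. The absolutely continuous part

From now on $Y$ is polyhedral. Write $\operatorname{av}_r$ for the mean over the coordinate ball $B_r(x_*)$. Let $\varphi_r$ be a standard mollifier of radius $r$ centred at $x_*$.

**Lemma 5.1.** *Let $F:Y\to\mathbb R$ be convex and 1-Lipschitz, and put $\psi=F\circ u$. For almost every $x_*\in\Omega'$ there is a polynomial $P$ of degree at most $2$ with $\operatorname{av}_r|\psi-P|=o(r^2)$.*

*Proof.* We have $\psi(x+tv)+\psi(x-tv)-2\psi(x)\ge-2m_{t,v}(x)$. By (3.5), the functions $m_{t,v}/t^2$ are bounded in $L^2_{\rm loc}$. So $\partial_v^2\psi$ is bounded below by an $L^2_{\rm loc}$ function, and is a measure. By polarization, $\nabla\psi\in BV_{\rm loc}$.

BV functions are differentiable in the $L^1$ sense almost everywhere, with derivative the density of the distributional derivative [AFP, Theorem 3.83]. Here that density is symmetric. So at almost every Lebesgue point $x_*$ of $\psi$ there is $P$ with $P(x_*)=\psi(x_*)$ and $\operatorname{av}_r|\nabla(\psi-P)|=o(r)$. Poincaré's inequality, summed over dyadic radii, gives the claim. ∎

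**Proposition 5.2.** *For almost every $x_*\in\Omega'$ there is a smooth map $q$ from a neighbourhood of $x_*$ into a cell of $Y$ such that:*

1. *at $x_*$, the tensors $\pi$ and $\partial\pi$ and the density of $S(\pi)$ equal $\pi_q$, $\partial\pi_q$ and $S(\pi_q)$;*
2. *the tension field $\tau=\operatorname{tr}\nabla dq$ satisfies $|\tau(x_*)|\le a(x_*)$.*

*Proof.* Cover the range of $u$ by the relative interiors of countably many small closed balls $\sigma$, each contained in a cell. We take $\sigma$ so small that, for suitable points $y_1,\dots,y_k$ of that $k$-dimensional cell, $\Phi=(d(\cdot,y_j))_j$ is a smooth chart on a neighbourhood of $\sigma$ in the cell. If $k=0$, then $\sigma$ is a point.

Fix one $\sigma$. It is compact and convex in $Y$. Let $p$ be the projection to it, and put
$$f=p\circ u,\qquad\rho=d(u,\sigma),\qquad\psi_j=d(u,y_j).$$
It suffices to treat almost every point $x_*$ of $A=u^{-1}(\operatorname{int}\sigma)$. We may therefore assume the following:

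* $x_*$ is a density point of $A$;
* it is a Lebesgue point of $\psi_j$, $a$, $a^2$, $b_{e_i}$, $\pi$ and $\partial\pi$;
* $\langle S(\pi),\varphi_r\rangle$ converges to the density of $S(\pi)$ at $x_*$;
* Lemma 5.1 holds at $x_*$ for $\rho$ and for each $\psi_j$.

*Step 1: second order contact.* Since $\rho=0$ on $A$, its polynomial is zero. Let $P_j$ be the polynomials of the $\psi_j$, and define $q=\Phi^{-1}(P_1,\dots,P_k)$. Near $x_*$ this is a smooth map to $\sigma$, with $q(x_*)=u(x_*)$.

Put $\eta=d(u,q)$. The chart $\Phi$ is bi-Lipschitz on $\sigma$, and $|d(f,y_j)-\psi_j|\le\rho$. Hence
$$\eta\le C\rho+C\sum_j|\psi_j-P_j|,$$
so $\operatorname{av}_r\eta=o(r^2)$. We improve this to
$$\operatorname{av}_r\eta^2=o(r^4).\tag{5.1}$$
Convexity of the distance and smoothness of $q$ give
$$\eta(x)\le\tfrac12\big(\eta(x+te_i)+\eta(x-te_i)\big)+m_{t,e_i}(x)+Ct^2 .$$
Fix $0<\epsilon<1/(4n)$ and average over $0<t<\epsilon r$. We get $\eta\le I_i\eta+\omega_i$, where $I_i$ averages over the segment $[x-\epsilon re_i,x+\epsilon re_i]$. By (3.5), $\operatorname{av}_{2r}\omega_i^2\le C\epsilon^4r^4$.

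Iterating over $i$ gives, on $B_r(x_*)$,
$$\eta\le I_1\cdots I_n\eta+\sum_iI_1\cdots I_{i-1}\omega_i .$$
The first term is at most $C\epsilon^{-n}\operatorname{av}_{2r}\eta=o(r^2)$ pointwise. So $\limsup_{r\to0}r^{-4}\operatorname{av}_r\eta^2\le C\epsilon^4$. Letting $\epsilon\to0$ proves (5.1). Note that $\rho\le\eta$ and $d(f,q)\le\eta$.

*Step 2: first derivatives.* Embed $\sigma$ smoothly and isometrically, in the Riemannian sense, in some $\mathbb R^N$, using Nash's theorem if $\kappa<0$. We regard $f$ and $q$ as $\mathbb R^N$-valued, so that $\pi_f=df\cdot df\le\pi$. Geodesics of $\sigma$ have bounded curvature in $\mathbb R^N$, so
$$|y-y'|^2\le d^2(y,y')\le|y-y'|^2+Cd^4(y,y')\qquad(y,y'\in\sigma).\tag{5.2}$$
We claim that
$$\operatorname{av}_r|\pi-\pi_f|=o(r^2),\qquad\operatorname{av}_r|df-dq|^2=o(r^2).\tag{5.3}$$

Let $v=e_i$, $t=\epsilon r$, and $x_j=x+jtv$ for $j=-1,0,1,2$. A subscript $j$ on a function denotes its value at $x_j$. The triangle inequality through $f_0$ and $f_1$, followed by Lemma 2.1, gives
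$$\tfrac13d^2(u_{-1},u_2)\le\mathcal E(x_{-1},x_0)+\rho_{-1}^2+d^2(f_0,f_1)+\mathcal E(x_1,x_2)+\rho_2^2 .$$
By the definition of $\delta$, the left side equals
$$\mathcal E(x_{-1},x_0)+\mathcal E(x_0,x_1)+\mathcal E(x_1,x_2)-\tfrac13\delta(x_{-1},x_2).$$
Since $\sigma$ is bounded, $d^4(f_0,f_1)\le C(t^4+\eta_0^2+\eta_1^2)$. With (5.2) we obtain
$$\mathcal E(x_0,x_1)-|f_1-f_0|^2\le\tfrac13\delta(x_{-1},x_2)+Ct^4+C\sum_j\eta_j^2.\tag{5.4}$$

The left side of (5.4) is exactly
$$t\int_0^t\Big((\pi-\pi_f)_{vv}(x+sv)+\Big|\partial_vf(x+sv)-\frac{f_1-f_0}t\Big|^2\Big)ds .$$
Moreover, $(f_1-f_0)/t$ differs from $\partial_vq(x+sv)$ by at most $Ct+(\eta_0+\eta_1)/t$. Divide (5.4) by $t^2$ and average over $x\in B_{2r}(x_*)$. By (3.1) and (5.1),
$$\operatorname{av}_r\big((\pi-\pi_f)_{vv}+|\partial_vf-\partial_vq|^2\big)\le C\epsilon^2r^2+\epsilon^{-2}o(r^2).$$
Let $r\to0$ and then $\epsilon\to0$. The tensor $\pi-\pi_f$ is positive semidefinite, so its diagonal entries control it. This proves (5.3).

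*Step 3: proof of (1).* Put $\zeta_i=\partial_iq(x_*)\cdot(f-q)$. By (5.3), and since $dq-dq(x_*)=O(r)$ on $B_r(x_*)$,
$$(\pi-\pi_q)_{ij}=\partial_i\zeta_j+\partial_j\zeta_i+\varepsilon_{ij},\qquad\operatorname{av}_r|\partial\zeta|=o(r),\qquad\operatorname{av}_r|\varepsilon|=o(r^2).$$
Test $\pi-\pi_q$, its first derivatives, and $S(\pi-\pi_q)=S(\varepsilon)$ against $\varphi_r$. Each derivative of $\varphi_r$ costs a factor $r^{-1}$, so all three pairings tend to zero.

*Step 4: proof of (2).* We use the radial variation of [GS]. Fix $y\in\sigma$ and put $\psi=d(u,y)$. For $0\le\varphi\in C_c^\infty(\Omega')$ and small $s>0$, let $u_s=[u,y]_{s\varphi}$ and $\alpha=1-s\varphi$. Comparison with Euclidean triangles gives
$$\operatorname{tr}\pi_{u_s}\le\alpha^2(\operatorname{tr}\pi-|\nabla\psi|^2)+|\nabla(\alpha\psi)|^2 .$$
Insert $u_s$ in (2.3) and let $s\to0$. The result is the distributional inequality
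$$\Delta\psi^2\ge2\operatorname{tr}\pi-2a\psi .$$
By (5.1), $\operatorname{av}_r|\psi^2-d^2(q,y)|=o(r^2)$. Testing against $\varphi_r$ therefore gives, at $x_*$,
$$\Delta\, d^2(q,y)\ge2|dq|^2-2a\,d(q,y).$$
Take $y=\exp_{q(x_*)}(se)$ with $|e|=1$. By the chain rule, the left side is $2|dq|^2-2s\langle\tau,e\rangle+O(s^2)$. Hence $\langle\tau(x_*),e\rangle\le a(x_*)$ for every unit vector $e$. ∎

## 6. The Bochner inequality

Let $M$ be a Riemannian manifold of dimension $n\ge2$. We use orthonormal frames, with the convention that $R_{ijij}$ is sectional curvature. Let $Q$ be a parallel symmetric bilinear form on $\Lambda^2TM$, with components $Q_{ijkl}=Q(e_i\wedge e_j,e_k\wedge e_l)$. Define
$$\mathcal D_Q\pi=\tfrac12\sum Q_{ijkl}\nabla_i\nabla_k\pi_{jl},\qquad Z_Q(\pi)=\tfrac14\sum Q_{ijkl}R_{ijkm}\pi_{ml}.$$

Let $q$ be a smooth map into a space of constant curvature $\kappa\le0$, and put $H=\nabla dq$. In a frame that diagonalizes $\pi_q$, with eigenvalues $\lambda_i$,
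$$\mathcal D_Q\pi_q=-\tfrac12\sum Q_{ijkl}\langle H_{ik},H_{jl}\rangle+|\kappa|\sum_{i<j}Q_{ijij}\lambda_i\lambda_j+Z_Q(\pi_q).\tag{6.1}$$
To check this, write $q_i=dq(e_i)$. By antisymmetry in $k,l$,
$$\sum_{k,l} Q_{ijkl}\nabla_k\langle q_j,q_l\rangle=\sum_{k,l} Q_{ijkl}\langle H_{jk},q_l\rangle.$$
Apply $\nabla_i$, use antisymmetry in $i,j$, and substitute the Ricci identity
$$\nabla_iH_{jk}-\nabla_jH_{ik}=\kappa\big(\langle q_j,q_k\rangle q_i-\langle q_i,q_k\rangle q_j\big)+\sum_mR_{ijkm}q_m .$$

**Theorem 6.1.** *Suppose $Q(v\wedge w,v\wedge w)\ge0$ for all $v,w$. Let $u$ be a map from $M$ to a polyhedral CAT(0) space with tension at most $a$. Then $\mathcal D_Q\pi_u$ is a Radon measure with nonnegative singular part. At almost every point, its density is the right side of (6.1) with $\pi_q=\pi_u$, where $\kappa$ is the curvature of a cell and $H$ is a vector-valued symmetric form with $|\operatorname{tr}H|\le a$.*

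*Proof.* In the coordinates of §2,
$$\mathcal D_Q\pi=-\tfrac14\sum Q^{ijkl}S(\pi)_{ijkl}+L\pi,$$
where $L$ is a first order operator with smooth coefficients. By Proposition 4.1, $L\pi\in L^1_{\rm loc}$ and the first term is a measure. By (4.2), its singular part is
$$\sum_jQ(\xi\wedge\zeta_j,\xi\wedge\zeta_j)\,|S|^s\ge0 .$$
By Proposition 5.2, the density at almost every $x_*$ is $\mathcal D_Q\pi_q(x_*)$, with $|\operatorname{tr}H|\le a(x_*)$. ∎

We will use forms $Q=\mathrm{Id}-\sum_\alpha A_\alpha\otimes A_\alpha$, where the $A_\alpha$ are skew matrices. For these, the first term of (6.1) is
$$\tfrac12\Big(|H|^2+\sum_\alpha\langle A_\alpha HA_\alpha^{\mathsf T},H\rangle\Big)-\tfrac12|\operatorname{tr}H|^2.\tag{6.2}$$

## 7. The form $Q$ on a symmetric space

**Lemma 7.1.** *Let $X$ be a symmetric space of noncompact type with no real or complex hyperbolic factor. After rescaling its irreducible factors, the form $Q=\mathrm{Id}+R$ satisfies:*

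1. *$Q\ge0$ on decomposable bivectors;*
2. *the first term of (6.1) is at least $-\frac12|\operatorname{tr}H|^2$;*
3. *there is $c>0$ with $Z_Q(\pi)\ge c\operatorname{tr}\pi$ for all $\pi\ge0$.*

*Proof.* Consider an irreducible factor, with Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$, Killing form $\beta$, and $n=\dim\mathfrak p$. Let $h$ be the dual Coxeter number of $\mathfrak g_{\mathbb C}$, or of $\mathfrak g$ if $\mathfrak g$ is complex. Put $\nu=2h$ if $\mathfrak g$ is complex, $\mathfrak{sl}_m(\mathbb H)$, $\mathfrak{sp}(p,q)$ or $\mathfrak f_{4(-20)}$. Put $\nu=h$ otherwise. Use the metrics $\beta/\nu$ on $\mathfrak p$ and $-\beta/\nu$ on $\mathfrak k$.

Every weight $\mu$ of $\mathfrak k$ on $\mathfrak p_{\mathbb C}$ then has $|\mu|\le1$. Indeed, when $\mathfrak g_{\mathbb C}$ is simple, the nonzero weights are restrictions of roots, and long roots have squared Killing length $1/h$. In the four special cases the bound improves to $1/(2h)$:

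* for $\mathfrak{sp}(p,q)$ and $\mathfrak f_{4(-20)}$, the weights are short roots;
* for $\mathfrak{sl}_m(\mathbb H)$, the nonzero weights $\pm\epsilon_i\pm\epsilon_j$ have squared length $1/(4m)$;
* for complex $\mathfrak g$, the nonzero weights are roots of $\mathfrak k$, and $\beta|_{\mathfrak k}$ is twice the Killing form of $\mathfrak k$.

Normalize every factor in this way. For (1) and (2), let $\mathfrak k$ and $\mathfrak p$ refer to all of $X$. Let $k_\alpha$ be an orthonormal basis of $\mathfrak k$ and put $A_\alpha=\operatorname{ad}k_\alpha|_{\mathfrak p}$. Then $R=-\sum A_\alpha\otimes A_\alpha$.

(1) Each $k\in\mathfrak k$ is conjugate into a maximal torus, so $\|\operatorname{ad}k|_{\mathfrak p}\|\le|k|$. For orthonormal $v,w$,
$$\sum_\alpha\langle A_\alpha v,w\rangle^2=\max_{|k|=1}\langle[k,v],w\rangle^2\le1 .$$

(2) By (6.2), it suffices to show that $-\sum A_\alpha\otimes A_\alpha$, now viewed as an operator on $\mathfrak p\otimes\mathfrak p$, is at most $1$. The Casimir operator acts on the irreducible module $V_\mu$ by $C(\mu)=\langle\mu,\mu+2\varrho\rangle$, where $\varrho$ is half the sum of the positive roots. Let $V_\mu,V_{\mu'}\subset\mathfrak p_{\mathbb C}$, and let $V_\lambda\subset V_\mu\otimes V_{\mu'}$. Since $\lambda$ is dominant and $\mu+\mu'-\lambda$ is a sum of positive roots, $C(\lambda)\le C(\mu+\mu')$. Our operator acts on $V_\lambda$ by
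$$\tfrac12\big(C(\lambda)-C(\mu)-C(\mu')\big)\le\langle\mu,\mu'\rangle\le1 .$$

(3) The functional $Z_Q$ is the sum of the corresponding functionals of the factors, so assume $X$ is irreducible. By invariance, $Z_Q(\pi)=c\operatorname{tr}\pi$. Taking $\pi=g$ gives $nc=\operatorname{tr}R^2+\operatorname{tr}R$, with traces taken on $\Lambda^2\mathfrak p$.

Since $\mathrm{Ric}=-\beta/2$, we have $\operatorname{tr}R=-n\nu/4$. The rank of $R$ is at most $\dim\mathfrak k$. By Cauchy–Schwarz,
$$nc\ge\frac{n\nu}4\Big(\frac{n\nu}{4\dim\mathfrak k}-1\Big).$$
It remains to check that $n\nu>4\dim\mathfrak k$.

| $\mathfrak g$ | $n$ | $\dim\mathfrak k$ | $\nu$ | $n\nu-4\dim\mathfrak k$ |
|---|---|---|---|---|
| $\mathfrak{sl}_m(\mathbb R)$, $m\ge3$ | $(m-1)(m+2)/2$ | $m(m-1)/2$ | $m$ | $m(m-1)(m-2)/2$ |
| $\mathfrak{sl}_m(\mathbb H)$, $m\ge3$ | $(m-1)(2m+1)$ | $m(2m+1)$ | $4m$ | $4m(2m+1)(m-2)$ |
| $\mathfrak{su}(p,q)$, $p,q\ge2$ | $2pq$ | $p^2+q^2-1$ | $p+q$ | $2p^2(q-2)+2q^2(p-2)+4$ |
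| $\mathfrak{so}(p,q)$, $p\ge2$, $q\ge3$ | $pq$ | $\binom p2+\binom q2$ | $p+q-2$ | $p(p-1)(q-2)+q(q-1)(p-2)$ |
| $\mathfrak{sp}(p,q)$, $p\ge1$, $q\ge2$ | $4pq$ | $p(2p+1)+q(2q+1)$ | $2(p+q+1)$ | $4p(2p+1)(q-1)+4q(2q+1)(p-1)$ |
| $\mathfrak{sp}_{2m}(\mathbb R)$, $m\ge2$ | $m(m+1)$ | $m^2$ | $m+1$ | $m(m-1)^2$ |
| $\mathfrak{so}^*(2m)$, $m\ge4$ | $m(m-1)$ | $m^2$ | $2m-2$ | $2m(m^2-4m+1)$ |
| complex, not $\mathfrak{sl}_2(\mathbb C)$ | $n$ | $n$ | $2h\ge6$ | $n(2h-4)$ |
| $\mathfrak g_{2(2)}$ | $8$ | $6$ | $4$ | $8$ |
| $\mathfrak f_{4(-20)}$ | $16$ | $36$ | $18$ | $144$ |

The last column is positive. The remaining algebras are $\mathfrak f_{4(4)}$ and the noncompact real forms of type $E$. Their pairs $(n,\dim\mathfrak k)$ are
$$(28,24),\ (42,36),\ (40,38),\ (32,46),\ (26,52),\ (70,63),\ (64,69),\ (54,79),\ (128,120),\ (112,136).$$
Each has $\dim\mathfrak k\le2n$ and $\nu\ge9$. ∎

## 8. Proofs of Theorem A and Corollary B

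Let $\Gamma$ act on a polyhedral CAT(0) space $Y$. A group with a bounded orbit has a fixed point. So we may assume $G$ is noncompact, and we may pass to subgroups of finite index.

Let $\bar G$ be the adjoint group of $G$ with compact factors removed, and let $X=\bar G/K$ be normalized as in Lemma 7.1. The map $\Gamma\to\bar G$ has finite kernel. We may assume that its image $\Lambda$ is a product of torsion-free irreducible lattices. Then $\Lambda$ acts on the fixed set $Y'\subset Y$ of the kernel, which is nonempty, closed and convex. Put $M=\Lambda\backslash X$. Energies and $L^2$ distances of equivariant maps are computed on $M$.

**Step 1: an equivariant map $u_0:X\to Y'$ of finite energy.** The lattice $\Lambda$ is square integrable. This means that there is a Borel $\Lambda$-equivariant map $w:\bar G\to\Lambda$ such that
$$L(g)^2=\int_{\Lambda\backslash\bar G}|w(x)^{-1}w(xg)|^2\,dx<\infty\qquad(g\in\bar G),$$
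where $|\cdot|$ is word length. This is immediate for cocompact lattices. For the irreducible nonuniform lattices that occur here it is due to Shalom: see [Sh1, §2] in higher rank and [Sh2, §3] in rank one. It passes to products. The function $L$ is measurable, symmetric and subadditive, so it is bounded on compact sets.

Fix $y_0\in Y'$ and put $F(x)=w(x)y_0$. Let $\phi$ be a smooth, compactly supported, left $K$-invariant probability density on $\bar G$. Let $W$ be a compact neighbourhood of $\operatorname{supp}\phi\cup\{1\}$. The function
$$N(x)=\int_Wd(F(x),F(xg))\,dg$$
lies in $L^2(\Lambda\backslash\bar G)$. In particular, $F$ is locally integrable.

Let $u_0(xK)$ be the barycentre of $F_*\big(\phi(x^{-1}g)\,dg\big)$. This map is equivariant, and for every $y\in Y'$,
$$d\big(u_0(xK),u_0(x'K)\big)\le\int|\phi(x^{-1}g)-\phi(x'^{-1}g)|\,d(F(g),y)\,dg .$$
So $u_0$ is locally Lipschitz. Taking $y=F(x)$ bounds its pointwise Lipschitz constant at $xK$ by $CN(x)$. Hence $E(u_0)<\infty$.

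**Step 2: energy is bounded by tension.** Let $u:X\to Y'\subset Y$ be equivariant, of finite energy, and of tension at most $a\in L^2(M)$. Theorem 6.1 and Lemma 7.1 give
$$\mathcal D_Q\pi_u\ge c\operatorname{tr}\pi_u-\tfrac12a^2\quad\text{on }M.$$
Convolve the indicators of a compact exhaustion of $M$ with a fixed smooth, compactly supported, radial probability kernel on $X$. This gives functions $\chi_j\in C_c^\infty(M)$ with $0\le\chi_j\le1$ and $|\nabla^2\chi_j|\le C$. On each compact set they equal $1$ for large $j$.

Since $Q$ is parallel,
$$|\langle\mathcal D_Q\pi_u,\chi_j\rangle|\le C\int|\nabla^2\chi_j|\operatorname{tr}\pi_u\longrightarrow0 .$$
Therefore
$$2c\,E(u)\le\int_Ma^2.\tag{8.1}$$

**Step 3: iteration.** We use a discrete gradient flow, in the spirit of Izeki–Nayatani [IN]. The equivariant maps $X\to Y'$ at finite $L^2$ distance $D$ from $u_0$ form a CAT(0) space. On it, $E$ is convex and lower semicontinuous. So we may define $u_{j+1}$ as the minimizer of $E+D^2(\cdot,u_j)$.

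Put $u=u_{j+1}$ and $a=d(u_{j+1},u_j)$. Comparing $u$ with $[u,f]_s$ gives
$$E(u)+\int a^2\le(1-s)E(u)+sE(f)+\int\big(a+s\,d(u,f)\big)^2 .$$
Letting $s\to0$ proves (2.3) for competitors with values in $Y'$. Composing with the projection $Y\to Y'$ proves it for competitors with values in $Y$. By (8.1) and minimality,
$$2c\,E(u_{j+1})\le D^2(u_{j+1},u_j)\le E(u_j)-E(u_{j+1}).$$
Thus $E(u_j)\le(1+2c)^{-j}E(u_0)$ and $\sum_jD(u_{j+1},u_j)<\infty$. The maps $u_j$ converge to an equivariant map of zero energy. This map is constant, and its value is fixed by $\Gamma$. Theorem A follows. ∎

For Corollary B, a finite index subgroup of the fundamental group of $M$ is a cocompact lattice in the adjoint form of $\mathrm{Sp}(m,1)$, $m\ge2$, or in $F_4^{-20}$. If $M$ were homotopy equivalent to a complex as in the statement, this lattice would act freely on its universal cover, which is a polyhedral CAT(0) space. This contradicts Theorem A. ∎

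## 9. Proof of Theorem C

Let $M$ be a closed Kähler manifold with complex structure $J$, and take $Q=\mathrm{Id}-J\otimes J$. For orthonormal $v,w$,
$$Q(v\wedge w,v\wedge w)=1-\langle Jv,w\rangle^2\ge0 .$$
Contracting a Kähler curvature tensor with the Kähler form gives the Ricci form, so $Z_Q=0$. Expression (6.2) equals $|H^{1,1}|^2-\frac12|\operatorname{tr}H|^2$, where $H^{1,1}=\frac12(H+JHJ^{\mathsf T})$. Thus (6.1) is the Siu–Sampson formula.

Suppose $M$ is homotopy equivalent to a finite, locally CAT($-1$), piecewise hyperbolic complex $Y_0$. Every map from a closed manifold to a compact nonpositively curved space is homotopic to a Lipschitz energy minimizer [KS, §2.7]. Let $u:M\to Y_0$ be such a minimizer in the class of a homotopy equivalence. Its local lifts have tension zero.

Apply Theorem 6.1, using the open cells of the universal cover of $Y_0$, so that $\kappa=-1$. Integrating over $M$ gives
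$$0\ge\int_M\Big(|H^{1,1}|^2+\sum_{i<j}\big(1-\langle Je_i,e_j\rangle^2\big)\lambda_i\lambda_j\Big).$$
The numbers $\langle Je_1,e_2\rangle^2$ and $\langle Je_1,e_3\rangle^2$ cannot both equal $1$. Hence $\pi_u$ has rank at most $2$ almost everywhere.

Let $u':Y_0\to M$ be a Lipschitz homotopy inverse. Then $u'\circ u$ is Lipschitz and has rank at most $2$ almost everywhere. Since $\dim_{\mathbb R}M\geq4$, the area formula shows that its image has measure zero. But it has degree one, so it is surjective. This contradiction proves Theorem C. ∎
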